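# The G-closure problem in three-dimensional elasticity is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The G-closure of a set of materials consists of the effective tensors of all composites made from them. We prove that no algorithm decides whether the identity belongs to the G-closure of a given finite set of rational elasticity tensors in three dimensions, even if the contrast is arbitrarily small. We regard the effective tensor as an abstract Dirichlet-to-Neumann operator and compress the coefficient to the range of the symmetrized gradient. This leads to a differential inclusion in which tilings of the plane can be encoded. On the other hand, we show that the G-closure can always be computed up to a prescribed error. Undecidability also holds for quasiconvex hulls and, in high dimensions, for conductivity.

Keywords: G-closure, homogenization, Dirichlet-to-Neumann operator, quasiconvexity, undecidability.

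MSC 2020: 74Q20, 35B27, 49J45, 03D35.

## 1 Introduction

A basic question in the theory of composites is which materials can be obtained by finely mixing given ones. This is the G-closure problem. For its history and its role in optimal design see [All], [Mil1] and [Tart].

We recall the problem for linear elasticity. Let $\mathbb S$ be the space of real symmetric $3\times3$ matrices. An elasticity tensor is a symmetric positive definite operator on $\mathbb S$. Let $\mathcal A$ be a finite set of elasticity tensors, called phases. A composite is a measurable map $a\colon\mathbb T^3\to\mathcal A$, where $\mathbb T=\mathbb R/\mathbb Z$. Its effective tensor $\Lambda_a$ is given by
$$\Lambda_ae:e=\min_{u\in H^1(\mathbb T^3)^3}\int_{\mathbb T^3}a(e+\nabla^su):(e+\nabla^su),$$
where $\nabla^s$ is the symmetrized gradient. The **G-closure** $\mathcal G(\mathcal A)$ is the closure of the set of all $\Lambda_a$. It also describes the limits of non-periodic mixtures, see [Rai].

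The G-closure of two isotropic conductors was found by Murat and Tartar (see [Tart]) and by Lurie and Cherkaev [LC]. For elasticity with unbounded contrast see [CS]. At finite contrast the problem has remained open, see [Mil2]. The usual strategy is to match laminates with bounds obtained from compensated compactness. Using an example of Šverák [Sve], Milton showed that laminates do not suffice in three-dimensional elasticity ([Mil1] Section 31.9, see also [Gra]). Kristensen [Kri] proved that the underlying notion of quasiconvexity is not local. These results rule out particular methods, but they leave open whether some other procedure solves the problem.

We show that there is no such procedure. *No algorithm decides, for a finite set $\mathcal A$ of rational elasticity tensors, whether $I\in\mathcal G(\mathcal A)$.* We also prove that *some algorithm computes $\mathcal G(\mathcal A)$ up to any prescribed Hausdorff distance.* Approximation from the inside is routine, and the point of the second result is a complete family of verifiable bounds. Together the two theorems settle the general G-closure problem as an algorithmic question. To our knowledge both are new. Our phases are anisotropic, their orientation is fixed and their number is not bounded. Special cases, such as two isotropic phases, are not decided here.

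We phrase the first step in the framework of ter Elst, Gordon and Waurick [EGW]. They attach a Dirichlet-to-Neumann operator to an abstract pair $\mathring G\subset G$, without using a boundary. They show that its inverse depends on the leading coefficient only through $(\iota^*a\iota)^{-1}$, where $\iota$ is the embedding of $\operatorname{ran}G$. The effective tensor is an operator of this kind. The difference between $\iota^*a^{-1}\iota$ and $(\iota^*a\iota)^{-1}$ measures a distance to $\operatorname{ran}G$, which is the defect in the classical Reuss bound. We choose the phases so that $\Lambda_a$ can approach $I$ only if this defect tends to zero. The compliance $a^{-1}$ must then almost solve a linear differential equation.

Into this equation we build the complex version of Šverák's example, described in [Mul] Section 4.7. We show that it forces a square lattice to appear at some scale, and we write a tiling on this lattice. Berger's theorem [Ber] then applies. Tilings have been used to prove undecidability for lattice models, notably in [CPW]. In our problem no lattice is given, and a composite may use arbitrarily many scales.

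The paper is arranged as follows. Section 2 contains the reduction to a linear condition. In Section 3 we prove the rigidity theorem which produces tilings. In Section 4 we construct the phases and prove undecidability, and in Section 5 we prove the approximation theorem. Section 6 treats quasiconvex hulls, conductivity and classical Dirichlet-to-Neumann operators.

## 2 The effective tensor as a Dirichlet-to-Neumann operator

We write $\sigma:\tau$ for the Frobenius inner product, $\xi\odot v=\frac12(\xi\otimes v+v\otimes\xi)$, and $\langle\cdot\rangle$ for the mean over the torus. An operator on $\mathbb S$ is **rational** if it maps rational matrices to rational matrices. Semi-algebraic sets and functions are always defined with rational coefficients. We use Tarski's theorem [Tars] that an algorithm decides all first-order statements about them.

Let $\mathring G$ be the operator $\nabla^s$ on periodic $H^1$-displacements. Let $G$ be the same operator on sums of affine and periodic displacements. By Korn's inequality $\mathcal E=\operatorname{ran}\mathring G$ is closed in $L_2(\mathbb T^3,\mathbb S)$. It consists of all $r$ with $\hat r(0)=0$ and $\hat r(\xi)\in\xi\odot\mathbb C^3$ for $\xi\neq0$. Moreover, $\operatorname{ran}G=\mathbb S\oplus\mathcal E$. Let $\iota$ be the embedding of $\operatorname{ran}G$ into $L_2(\mathbb T^3,\mathbb S)$, and let $\kappa\colon\operatorname{ran}G\to\mathbb S$ be the mean.

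For each $e\in\mathbb S$ there is a unique $r\in e+\mathcal E$ with $ar\perp\mathcal E$. We call it the **cell solution**. Then $\Lambda_ae=\langle ar\rangle$. So the mean strain is the Dirichlet datum and the mean stress is the Neumann datum.

Statement (a) below is the analogue of [EGW] Proposition 3.7 and Lemma 4.4. The other two statements are the Reuss and Voigt bounds with their defects.

**Lemma 2.1.** *Let $a$ be a composite and let $\sigma,e\in\mathbb S$.*

(a) $\Lambda_a^{-1}=\kappa(\iota^*a\iota)^{-1}\kappa^*$.

(b) *One has*
$$\langle a^{-1}\rangle\sigma:\sigma-\Lambda_a^{-1}\sigma:\sigma=\min_{r\in\operatorname{ran}G}\|a^{1/2}(a^{-1}\sigma-r)\|_2^2 ,$$
*and the minimizer has mean $\Lambda_a^{-1}\sigma$.*

(c) *One has*
$$\langle a\rangle e:e-\Lambda_ae:e=\min_{q\perp\mathcal E}\|a^{-1/2}(ae-q)\|_2^2 ,$$
*and the minimizer has mean $\Lambda_ae$.*

*Proof.* '(a)'. Let $r=(\iota^*a\iota)^{-1}\sigma$. Then $ar-\sigma\perp\operatorname{ran}G$, so $ar\perp\mathcal E$ and $\langle ar\rangle=\sigma$. Hence $\Lambda_a\kappa r=\sigma$.

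'(b)'. The same $r$ is the orthogonal projection of $a^{-1}\sigma$ onto $\operatorname{ran}G$ for the inner product $(a\,\cdot,\cdot)$. Since $(ar,r)=\sigma:\kappa r$, the identity is Pythagoras' theorem.

'(c)'. Let $r$ be the cell solution for $e$. Since $e-r\in\mathcal E$, the field $ar$ is the orthogonal projection of $ae$ onto $\mathcal E^\perp$ for the inner product $(a^{-1}\cdot,\cdot)$. Also $(ar,r)=\Lambda_ae:e$. ∎

Set $\omega=\operatorname{diag}(0,0,1)\in\mathbb S$. Let $B$ be a symmetric operator on $\mathbb S$ with $B\omega=0$ and $\|B\|\le\frac1{10}$. Define the elasticity tensor $a_B$ by
$$a_B=(I+B)^{-1}\ \text{ on }\omega^\perp\qquad\text{and}\qquad a_B\,\omega=(1-\operatorname{tr}B)\,\omega .$$

**Proposition 2.2.** *Let $\mathcal B$ be a finite set of such operators. The following are equivalent.*

(i) $I\in\mathcal G(\{a_B:B\in\mathcal B\})$.

(ii) *There are measurable $B_k\colon\mathbb T^3\to\mathcal B$ such that, for all $\sigma\in\mathbb S$,*
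$$\operatorname{dist}(B_k\sigma,\mathcal E)\to0\qquad\text{and}\qquad\operatorname{dist}\big((\operatorname{tr}B_k)\,\omega,\mathcal E^\perp\big)\to0.\tag{1}$$

*Proof.* For measurable $B_k\colon\mathbb T^3\to\mathcal B$ write $a_k=a_{B_k}$ and $\Lambda_k=\Lambda_{a_k}$.

'(i)⇒(ii)'. Suppose $\Lambda_k\to I$. Let $\sigma_1,\dots,\sigma_5$ be an orthonormal basis of $\omega^\perp$. At every point
$$\sum_la_k^{-1}\sigma_l:\sigma_l+a_k\omega:\omega=6 .$$
Hence the five minima in Lemma 2.1(b) for the $\sigma_l$ and the minimum in Lemma 2.1(c) for $\omega$ have a sum which tends to zero. So $\sigma_l+B_k\sigma_l$ is within $o(1)$ of $\Lambda_k^{-1}\sigma_l+\mathcal E$, and $(1-\operatorname{tr}B_k)\omega$ is within $o(1)$ of $\mathcal E^\perp$. This gives (1).

'(ii)⇒(i)'. Elements of $\mathcal E$ have mean zero, so $\langle B_k\rangle\to0$. By (1) the same six minima tend to zero. Taking the means of the minimizers gives $\Lambda_k^{-1}\sigma_l\to\sigma_l$ and $\Lambda_k\omega\to\omega$. The $\Lambda_k$ are bounded, so $\Lambda_k\to I$. ∎

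## 3 Tilings and rigidity

Let $\nu_1=(1,0)$, $\nu_2=(0,1)$ and $\nu_3=(1,1)$. A **tile set** consists of a number $N\in\mathbb N$ and relations $R_1,R_2\subset\{1,\dots,N\}^2$. A **tiling** of $F\subset\mathbb Z^2$ is a map $T\colon F\to\{1,\dots,N\}$ such that $(T(p),T(p+\nu_l))\in R_l$ whenever $l\in\{1,2\}$ and $p,p+\nu_l\in F$. By a diagonal argument, $\mathbb Z^2$ has a tiling if each finite subset has one. Berger [Ber] proved that no algorithm decides whether a given tile set admits a tiling of $\mathbb Z^2$.

In this section a tile set is fixed. The letters $c$ and $C$, and the constants implicit in $O(\cdot)$, are absolute.

Define $Z\colon\mathbb R^2\to\mathbb C^3$ by $Z_j(x)=e^{\mathrm i\pi\nu_j\cdot x}$. Set
$$\gamma(x)=\cos\pi x_1+\cos\pi x_2\qquad\text{and}\qquad U_t=\{x\in[-1,1]^2:\gamma(x)>t\}.$$
Then $U_0=\{|x_1|+|x_2|<1\}$. For $0\le t<t'<2$ the set $U_{t'}$ is star-shaped and relatively compact in $U_t$.

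For $p\in\mathbb Z^2$ let $[p]=1$ if $p_1+p_2$ is odd and $[p]=2$ otherwise. The sets $p+U_0$ with a fixed value of $[p]$ are disjoint. Put
$$\gamma_p(z)=(-1)^{p_1}\operatorname{Re}z_1+(-1)^{p_2}\operatorname{Re}z_2 .$$
Then $\gamma_p(Z(x))=\gamma(x-p)$, and $\gamma_p$ has Lipschitz constant $\sqrt2$.

Let $\mathbb S_2$ be the space of real symmetric $2\times2$ matrices, with identity $I_2$. Let $\mathcal K$ be the set of all $(z,E_1,E_2)\in\mathbb C^3\times\mathbb S_2\times\mathbb S_2$ which satisfy the following for all $p\in\mathbb Z^2$ and $l\in\{1,2\}$.

- **(K1)** $|z_1|=|z_2|=1$ and $z_3=z_1z_2$.
- **(K2)** If $\gamma_p(z)>\frac12$, then $E_{[p]}=tI_2$ with $t\in\{1,\dots,N\}$.
- **(K3)** If $q=p+\nu_l$ and $|z-Z(\frac{p+q}2)|<\frac14$, then $E_{[p]}=tI_2$ and $E_{[q]}=t'I_2$ with $(t,t')\in R_l$.

These conditions depend only on $p$ modulo $2\mathbb Z^2$. So $\mathcal K$ is closed and semi-algebraic.

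**Lemma 3.1.** *Let $T\colon\mathbb Z^2\to\{1,\dots,N\}$ be any map. Let $E_1,E_2\colon\mathbb R^2\to\mathbb S_2$ satisfy $E_{[p]}=T(p)I_2$ on $p+U_{1/2}$ for all $p$. Then $(Z(x),E_1(x),E_2(x))\in\mathcal K$, unless $x\in p+U_0$ and $(T(p),T(p+\nu_l))\notin R_l$ for some $p$ and $l$.*

*Proof.* Condition (K1) is clear. If $\gamma(x-p)>\frac12$, then $x\in p+2\mathbb Z^2+U_{1/2}$, which gives (K2).

Suppose $|Z(x)-Z(m)|<\frac14$, where $m=\frac{p+q}2$. After shifting $p$ and $q$ by an element of $2\mathbb Z^2$, both coordinates of $x-m$ have modulus less than $\frac18$. Since $\gamma(m-p)=\gamma(m-q)=1$, we get $x\in(p+U_{1/2})\cap(q+U_{1/2})$. So (K3) holds if $(T(p),T(q))\in R_l$. ∎

The main result of this section is a converse. It is essential that the tolerance $\varepsilon$ does not depend on the size of the region to be tiled.

**Theorem 3.2.** *There is an absolute constant $c_0>0$ with the following property. Let $M\ge N$ and $0<\varepsilon\le c_0M^{-4}$. For $k\in\mathbb N$ let $(z^k,E_1^k,E_2^k)$ be measurable on $\mathbb T^2$, with values within distance $\varepsilon$ of $\mathcal K$ and with $|E_i^k|\le M$. Let $u_j^k\in H^1(\mathbb T^2,\mathbb C)$ and $w_i^k\in H^1(\mathbb T^2,\mathbb R^2)$. Suppose that*
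$$f_k=\sum_{j=1}^3|\nabla u_j^k-z_j^k\nu_j|^2+\sum_{i=1}^2|\nabla^sw_i^k-E_i^k|^2$$
*tends to zero in $L_1(\mathbb T^2)$. Then $\mathbb Z^2$ has a tiling.*

The proof uses a variant of Hyers' stability theorem [Hye].

**Lemma 3.3.** *Let $\varepsilon>0$ be smaller than a suitable absolute constant. Let $\zeta_1,\zeta_2,\zeta_3\colon\mathbb R\to\mathbb C$ be measurable, with $|\zeta_j|\le2$ and with $|\zeta_1|\ge\frac12$ on a set of positive measure. Put $z_j(x)=\zeta_j(\nu_j\cdot x)$. Suppose that, almost everywhere,*
$$z_1z_2=z_3+O(\varepsilon),\qquad z_3\overline{z_2}=z_1+O(\varepsilon),\qquad z_3\overline{z_1}=z_2+O(\varepsilon).\tag2$$
*Then there are $\lambda\in\mathbb R$ and $x_0\in\mathbb R^2$ such that $z(x)=Z(\lambda x+x_0)+O(\varepsilon)$ almost everywhere.*

*Proof.* The first two relations give $\zeta_1(s)(1-|\zeta_2(t)|^2)=O(\varepsilon)$ for almost all $(s,t)$. Hence $|\zeta_2|=1+O(\varepsilon)$. The first and third relations then give the same for $\zeta_1$, and therefore for $\zeta_3$.

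By (2), the continuous functions
$$s\mapsto\int_0^1\zeta_3(s+t)\overline{\zeta_2(t)}\,dt,\qquad t\mapsto\int_0^1\zeta_3(s+t)\overline{\zeta_1(s)}\,ds,\qquad r\mapsto\int_0^1\zeta_1(s)\zeta_2(r-s)\,ds$$
agree almost everywhere with $\zeta_1,\zeta_2,\zeta_3$ up to $O(\varepsilon)$. In particular they have no zeros. So $\zeta_j=e^{\mathrm i\pi\theta_j}+O(\varepsilon)$ with continuous $\theta_j\colon\mathbb R\to\mathbb R$.

The continuous function $\theta_1(s)+\theta_2(t)-\theta_3(s+t)$ stays within $O(\varepsilon)$ of $2\mathbb Z$. After adding an even integer to $\theta_3$, it is $O(\varepsilon)$ everywhere. Thus all $\theta_j-\theta_j(0)$ agree with $\theta=\theta_3-\theta_3(0)$ up to $O(\varepsilon)$, and $\theta(s+t)=\theta(s)+\theta(t)+O(\varepsilon)$.

It follows that $2^{-n}\theta(2^ns)$ converges uniformly to a continuous additive function $\lambda s$, and that $\theta(s)=\lambda s+O(\varepsilon)$. Take $x_0=(\theta_1(0),\theta_2(0))$. ∎

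**Proof of Theorem 3.2.** Regard all functions as periodic functions on $\mathbb R^2$.

*Step 1. Choice of a scale.* By the weak type $(1,1)$ estimate for the maximal function there is a Lebesgue point $x_k$ of $z_1^k$ such that the mean of $f_k$ over every disc centred at $x_k$ is at most $C\|f_k\|_{L_1(\mathbb T^2)}$.

The mean of $z_1^k$ over $B(x_k,r)$ depends continuously on $r$. As $r\to0$ it tends to a number of modulus at least $1-\varepsilon$. As $r\to\infty$ it tends to $\langle z_1^k\rangle$. Moreover $\langle z_1^k\rangle\to0$, because $\langle\nabla u_1^k\rangle=0$. So for large $k$ there is a radius $r_k$ at which this mean has modulus $\frac12$.

Compose all functions with $x\mapsto x_k+r_kx$, and divide $u_j^k$ and $w_i^k$ by $r_k$. We keep the notation. Now $f_k\to0$ in $L_{1,\mathrm{loc}}(\mathbb R^2)$, and the mean of $z_1^k$ over the unit disc has modulus $\frac12$.

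*Step 2. The lattice.* Subtract constants from the $u_j^k$ and pass to a subsequence. Then $z^k\to z$ weakly$^*$ in $L_\infty$ and $u_j^k\to u_j$ weakly in $H^1_{\rm loc}$, with $\nabla u_j=z_j\nu_j$. Hence $z_j$ is a function of $\nu_j\cdot x$.

Jacobians of weakly convergent $H^1$-maps in the plane converge in the sense of distributions, and $\det(\nu_j,\nu_l)=\pm1$ for $j\neq l$. Therefore $z_j^kz_l^k\to z_jz_l$ and $z_j^k\overline{z_l^k}\to z_j\overline{z_l}$ weakly$^*$ for $j\ne l$. By (K1) the relations (2) hold for $z^k$, and so they hold for $z$.

The mean of $z_1$ over the unit disc has modulus $\frac12$. Hence Lemma 3.3 applies, and $\lambda\neq0$ if $c_0$ is small. After one more affine rescaling, independent of $k$, we may assume that $z=Z+O(\varepsilon)$. Since
$$|z_j^k-Z_j|^2\le(1+\varepsilon)^2+1-2\operatorname{Re}\big(z_j^k\overline{Z_j}\big),$$
we obtain
$$\limsup_{k\to\infty}\int_{p+U_0}\big(|z^k-Z|^2+f_k\big)\le C\varepsilon\tag3$$
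for every $p\in\mathbb Z^2$.

*Step 3. The tiles.* Let $F\subset\mathbb Z^2$ be finite. Fix $k$ such that the integral in (3) is at most $2C\varepsilon$ for all $p\in F$. For each $x$ choose $(\tilde z,\tilde E_1,\tilde E_2)\in\mathcal K$ within distance $\varepsilon$ of $(z^k,E_1^k,E_2^k)(x)$. Call $x$ good if $|z^k(x)-Z(x)|\le\frac1{10}$.

Let $p\in F$. The points of $p+U_0$ which are not good form a set of measure at most $C\varepsilon$. If $x\in p+U_{3/4}$ is good, then $\gamma_p(\tilde z)>\frac12$, so (K2) applies. Write $\nabla^sw^k_{[p]}=\tau I_2+E^\circ$ with $E^\circ$ trace-free. Then
$$\|E^\circ\|_{L_2(p+U_{3/4})}+\big\|\operatorname{dist}(\tau,\{1,\dots,N\})\big\|_{L_2(p+U_{3/4})}\le CM\sqrt\varepsilon.\tag4$$

Every planar symmetrized gradient $E$ satisfies $\Delta\operatorname{tr}E=\operatorname{div}\operatorname{div}E$. So $\Delta\tau=\operatorname{div}\operatorname{div}E^\circ$. The Fourier multiplier $\Delta^{-1}\operatorname{div}\operatorname{div}$ is bounded on $L_2(\mathbb R^2)$. Hence
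$$h=\tau-\Delta^{-1}\operatorname{div}\operatorname{div}(\mathbf 1_{p+U_{3/4}}E^\circ)$$
is harmonic on $p+U_{3/4}$, and on this set $\|h-\tau\|_2\le CM\sqrt\varepsilon$ and $\|h\|_2\le CM$. Consequently $|\nabla h|\le CM$ on $p+U_{13/16}$.

Suppose that $\operatorname{dist}(h,\{1,\dots,N\})\ge\frac14$ at some point of $p+U_{7/8}$. Then this distance is at least $\frac18$ on a disc of radius $c/M$, and (4) gives $c/M\le CM\sqrt\varepsilon$. This is false if $c_0$ is small. Since $U_{7/8}$ is connected, there is a $T(p)\in\{1,\dots,N\}$ with $|h-T(p)|<\frac14$ on $p+U_{7/8}$. By Chebyshev's inequality,
$$\big|\tfrac12\operatorname{tr}E^k_{[p]}-T(p)\big|<\tfrac12\tag5$$
on $p+U_{7/8}$ outside a set of measure $CM^2\varepsilon$.

*Step 4. The matching rules.* Let $p$ and $q=p+\nu_l$ belong to $F$, and put $m=\frac{p+q}2$. There is a disc about $m$, of absolute radius, which lies in $(p+U_{7/8})\cap(q+U_{7/8})$ and on which $|Z-Z(m)|\le\frac1{20}$. If $c_0$ is small, this disc contains a good point at which (5) holds for both $p$ and $q$.

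At that point $|\tilde z-Z(m)|<\frac14$. So (K3) gives $\tilde E_{[p]}=tI_2$ and $\tilde E_{[q]}=t'I_2$ with $(t,t')\in R_l$. By (5), $t=T(p)$ and $t'=T(q)$. Thus $T$ is a tiling of $F$. Since $F$ was arbitrary, $\mathbb Z^2$ has a tiling. ∎

## 4 Undecidability

This section contains the proof of our main theorem.

**Theorem 4.1.** *There is an algorithm which assigns to each tile set and each rational $\eta>0$ a finite set $\mathcal A$ of rational elasticity tensors with the following properties.*

(a) *$\|a-I\|<\eta$ for all $a\in\mathcal A$.*

(b) *$I\in\mathcal G(\mathcal A)$ if and only if $\mathbb Z^2$ has a tiling.*

*In particular, no algorithm decides whether $I\in\mathcal G(\mathcal A)$.*

We first place the fields of Section 3 inside one compliance tensor. Identify $\mathbb R^2$ with $\mathbb R^2\times\{0\}$ and $\mathbb S_2$ with the upper left block of $\mathbb S$. Put
$$\Pi_j=\nu_j\otimes\nu_j,\qquad s_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad s_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},$$
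and $(\mu_1,\dots,\mu_5)=(\Pi_1,\Pi_2,\Pi_3,s_1,s_2)$. For $\beta\in\mathbb R^5$ define
$$P(\beta)\sigma=\sum_{l=1}^5\beta_l\,(\mu_l:\sigma)\,\mu_l .$$
The five quadratic forms $(\mu_l:\sigma)^2$ are linearly independent, and $(\mu_l:s_1)(\mu_l:s_2)=0$ for all $l$. So the $P(\beta)$ are exactly the symmetric operators $P$ on $\mathbb S_2$ with $Ps_1:s_2=0$, extended by zero to $\mathbb S$.

Let $y=(z,\beta)\in\mathbb C^3\times\mathbb R^5=\mathbb R^{11}$, and write $z_j=\alpha_j+\mathrm i\alpha_j'$. Set
$$A_1=\alpha_2'\Pi_2+\alpha_3\Pi_3,\qquad A_2=\alpha_1'\Pi_1+\alpha_3'\Pi_3,\qquad A_3=\alpha_1\Pi_1+\alpha_2\Pi_2 .$$
For $\sigma\in\mathbb S$ put $\sigma_{(i)}=(\sigma_{1i},\sigma_{2i})\in\mathbb R^2$. Define the symmetric operator $B(y)$ on $\mathbb S$ by
$$B(y)\sigma:\sigma=\sum_{i=1}^3\sigma_{(i)}\cdot A_i\sigma_{(3)}+\alpha_1\sigma_{11}\sigma_{12}+P(\beta)\sigma:\sigma .\tag6$$
Then $B$ is linear and $B(y)\omega=0$.

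Three symmetric matrices $A_i$ are determined by the sum in (6). This is clear for $A_3$. If the terms with $i\le2$ add up to zero for all $\sigma$, then $A_1\nu_1=A_2\nu_2=A_1\nu_2+A_2\nu_1=0$, and so $A_1=A_2=0$. It follows that $B$ is injective.

Let $\xi\in\mathbb R^3\setminus\{0\}$. We call a symmetric operator on $\mathbb S$ **$\xi$-compatible** if its range lies in $\xi\odot\mathbb R^3$. The orthogonal complement of this space is $\{\sigma:\sigma\xi=0\}$. So an equivalent condition is that the quadratic form equals $\Phi\sigma\xi\cdot\sigma\xi$ for some $\Phi\in\mathbb S$.

**Lemma 4.2.**

(a) *If $b$ is a coordinate vector of $\mathbb R^{11}$, then $B(b)$ is $\xi$-compatible for some $\xi\in\mathbb Z^2\setminus\{0\}$. For the coordinates $\alpha_j$ and $\alpha_j'$ one can take $\xi=\nu_j$.*

(b) *Suppose that $B(z,\beta)$ is $\xi$-compatible and $\xi_3\operatorname{tr}B(z,\beta)=0$. Then $z_j=0$ unless $\xi$ is parallel to $\nu_j$. Moreover, $P(\beta)$ is $\xi$-compatible.*

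*Proof.* '(a)'. One has $\sigma_{(i)}\cdot\Pi_j\sigma_{(3)}=(\sigma\nu_j)_i(\sigma\nu_j)_3$ and $\sigma_{11}\sigma_{12}=(\sigma\nu_1)_1(\sigma\nu_1)_2$. Also $\Pi_j=\nu_j\odot\nu_j$, $s_1=\nu_3\odot(1,-1)$ and $s_2=2\nu_1\odot\nu_2$.

'(b)'. Write (6) as $\Phi\sigma\xi\cdot\sigma\xi$. First let $\xi_3=0$. Then $(\sigma\xi)_i=\xi\cdot\sigma_{(i)}$. Comparing the terms which contain $\sigma_{(3)}$ shows that each $A_i$ is a multiple of $\xi\otimes\xi$. A combination of two different $\Pi_j$ with non-zero coefficients has rank two. So $z_j\ne0$ implies that $\xi$ is parallel to $\nu_j$.

Next let $\xi_3\neq0$. Since $B(y)\omega=0$, we have $\Phi\in\mathbb S_2$. The first two components of $\sigma\xi$ form the vector $\sum_i\xi_i\sigma_{(i)}$. Therefore
$$A_1=2\xi_1\xi_3\Phi,\qquad A_2=2\xi_2\xi_3\Phi,\qquad A_3=\xi_3^2\Phi .$$
In particular $\Phi$ is diagonal. There are three cases.

- If $\xi_1\neq0$, then $\alpha_3=0$ and $\Phi\in\mathbb R\Pi_2$.
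- If $\xi_2\ne0$, then $\alpha_3'=0$ and $\Phi\in\mathbb R\Pi_1$.
- If $\xi_1=\xi_2=0$, then $0=B(y)s_1:s_2=\alpha_1/2$ and $\Phi\in\mathbb R\Pi_2$.

In each case $B(y)$ is semidefinite. Its trace is zero, so $y=0$.

Whether or not $\xi_3=0$, Statement (a) now shows that $B(z,0)$ is $\xi$-compatible. Hence so is $P(\beta)=B(z,\beta)-B(z,0)$. ∎

The next lemma lets us write one tile without disturbing its neighbours.

**Lemma 4.3.** *For $i\in\{1,2\}$ there is a $\beta^{(i)}\in C_c^\infty(U_0,\mathbb R^5)$ such that $P_i=P(\beta^{(i)})$ has the following properties.*

(a) *For each $\sigma\in\mathbb S$ there is a $w\in C_c^\infty(U_0,\mathbb R^2)$ with $P_i\sigma=\nabla^sw$.*

(b) *$P_is_{3-i}=0$ everywhere, and $P_is_i=I_2$ on $U_{1/2}$.*

*Proof.* Choose $\psi\in C_c^\infty(U_0)$ equal to $\frac1{24}|x|^2(x\cdot s_ix)$ on $U_{1/2}$. On that set $\Delta\psi=\frac12x\cdot s_ix$. Let $Q(\xi)=\xi\odot s_i\xi$ and define
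$$P_i\sigma=Q(\partial)\big((Q(\partial):\sigma)\psi\big).$$
Then $P_i$ is symmetric. Since $Q(\partial)\phi=\nabla^s(s_i\nabla\phi)$, Statement (a) holds. Moreover, $Q(\xi):s_l=s_i\xi\cdot s_l\xi=\delta_{il}|\xi|^2$, and $s_i\nabla\Delta\psi=x$ on $U_{1/2}$. This gives (b). In particular $P_is_1:s_2=0$, so $P_i$ is of the form $P(\beta^{(i)})$. ∎

Finally, we need to pass from a smooth field to one with finitely many values.

**Lemma 4.4.** *Let $\varphi\in C^\infty(\mathbb T^2,\mathbb R)$ and $\xi\in\mathbb Z^2\setminus\{0\}$. For $L\in\mathbb N$ put $\varphi^L(x)=\lfloor\varphi(x)+\{L\xi\cdot x\}\rfloor$, where $\{\cdot\}$ is the fractional part. Then there are Lipschitz functions $v_L$ on $\mathbb T^2$ such that $\|(\varphi^L-\varphi)\xi-\nabla v_L\|_\infty\to0$.*

*Proof.* Take
$$v_L(x)=\frac1L\int_0^{\{L\xi\cdot x\}}\big(\lfloor\varphi(x)+s\rfloor-\varphi(x)\big)\,ds .$$
The integral over $[0,1]$ vanishes, so $v_L$ is Lipschitz. Differentiating the upper limit gives $(\varphi^L-\varphi)\xi$. The remaining term is bounded by $2|\nabla\varphi|/L$. ∎

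**Proof of Theorem 4.1.** *Step 1. The phases.* Fix an integer $C_0$ which bounds $|\beta^{(1)}|$ and $|\beta^{(2)}|$. Set
$$\mathcal Y=\{(z,\beta):|\beta|\le2C_0N\text{ and }(z,P(\beta)s_1,P(\beta)s_2)\in\mathcal K\}.$$
This set is compact and semi-algebraic, and it contains $(Z(\frac12,\frac12),0)$. Let $\delta=1/(C_1N^4)$. Let $Y$ be the set of vertices of those closed cubes of the grid $\delta\mathbb Z^{11}$ which meet $\mathcal Y$.

If $(z,\beta)\in Y$, then $(z,P(\beta)s_1,P(\beta)s_2)$ lies within $\varepsilon=C\delta$ of $\mathcal K$, and $|P(\beta)s_i|\le M=CN$. We fix the absolute integer $C_1$ so large that $\varepsilon\le c_0M^{-4}$.

By Tarski's theorem the finite set $Y$ can be computed. Define
$$\mathcal A=\{a_{\rho B(y)}:y\in Y\},$$
where the rational number $\rho>0$ is so small that $\|\rho B(y)\|\le\frac1{10}$ on $Y$ and Statement (a) holds. By Proposition 2.2, $I\in\mathcal G(\mathcal A)$ if and only if there are measurable $y_k\colon\mathbb T^3\to Y$ such that $B_k=B(y_k)$ satisfies (1).

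*Step 2. A tiling gives composites.* Let $T$ be a tiling of $\mathbb Z^2$. Let $T_n$ be the $2n$-periodic extension of its restriction to $\{0,\dots,2n-1\}^2$. Put
$$\beta(x)=\sum_{p\in\mathbb Z^2}T_n(p)\,\beta^{([p])}(x-p)\qquad\text{and}\qquad y(x)=\big(Z(2nx),\beta(2nx)\big).$$
Then $y$ is smooth on $\mathbb T^2$. We regard it as a function on $\mathbb T^3$ which is independent of $x_3$. Each $Z_j$ is a plane wave with direction $\nu_j$ and mean zero. So Lemmas 4.2(a) and 4.3(a) give $B(y)\sigma\in\mathcal E$ for all $\sigma$.

By Lemma 4.3(b), $P(\beta)s_{[p]}=T_n(p)I_2$ on $p+U_{1/2}$. Also $|\beta|\le2C_0N$. The map $T_n$ can violate the matching rules only along the boundaries of its period cells. Hence Lemma 3.1 shows that $y\in\mathcal Y$ outside a set of measure $C/n$.

Apply Lemma 4.4 to each coordinate of $y/\delta$, with the vector $\xi$ from Lemma 4.2(a), and multiply by $\delta$. We obtain a field $y^L$ such that $y^L(x)$ is a vertex of a grid cube containing $y(x)$. Moreover, $\operatorname{dist}(B(y^L-y)\sigma,\mathcal E)\to0$ as $L\to\infty$.

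Where $y\notin\mathcal Y$, replace $y^L$ by a fixed element of $Y$. For large $L$ this gives $y_n\colon\mathbb T^3\to Y$ with
$$\operatorname{dist}(B(y_n)\sigma,\mathcal E)\le CNn^{-1/2}|\sigma| .$$
Since $y_n$ is independent of $x_3$, we also have $(\operatorname{tr}B(y_n))\,\omega\perp\mathcal E$. So (1) holds.

*Step 3. Composites give a tiling.* Suppose that $y_k=(z^k,\beta^k)\colon\mathbb T^3\to Y$ and that $B(y_k)$ satisfies (1). Then $\langle y_k\rangle\to0$, because $B$ is injective. Let $\Gamma_\xi$ be the orthogonal projection of $\mathbb S$ onto $\xi\odot\mathbb R^3$. Consider the non-negative quadratic forms
$$\mathfrak a_\xi(y)=\|(I-\Gamma_\xi)B(y)\|_{\rm HS}^2+|\operatorname{tr}B(y)|^2|\Gamma_\xi\omega|^2,$$
$$\mathfrak b_\xi(y)=\sum_{j=1}^3|z_j|^2\operatorname{dist}(\nu_j,\mathbb R\xi)^2+\sum_{i=1}^2|(I-\Gamma_\xi)P(\beta)s_i|^2$$
on $\mathbb R^{11}$. They depend continuously on $\xi/|\xi|$. Note that $\Gamma_\xi\omega=0$ if and only if $\xi_3=0$. So by Lemma 4.2(b), $\mathfrak a_\xi(y)=0$ implies $\mathfrak b_\xi(y)=0$. By compactness, for every $t>0$ there is a $C_t$ such that
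$$\mathfrak b_\xi(y)\le t|y|^2+C_t\,\mathfrak a_\xi(y)$$
for all $y$ and all $\xi\neq0$. The same inequality holds for the Hermitian extensions of the forms to $\mathbb C^{11}$.

By (1) and Plancherel's theorem, $\sum_{\xi\ne0}\mathfrak a_\xi(\hat y_k(\xi))\to0$. The $y_k$ are bounded, so also $\sum_{\xi\neq0}\mathfrak b_\xi(\hat y_k(\xi))\to0$. Since $\langle y_k\rangle\to0$, there are periodic $u_j^k$ and $w_i^k$ such that
$$\nabla u_j^k-z_j^k\nu_j\to0\qquad\text{and}\qquad\nabla^sw_i^k-P(\beta^k)s_i\to0$$
in $L_2(\mathbb T^3)$.

By Fubini's theorem we can choose for each $k$ a slice $x_3=\text{const}$ such that these errors tend to zero in $L_2(\mathbb T^2)$. On the slices, keep the first two components of $w_i^k$ and put $E_i^k=P(\beta^k)s_i$. Theorem 3.2 gives a tiling of $\mathbb Z^2$.

This proves (b). The last assertion follows from Berger's theorem. ∎

## 5 Approximation of the G-closure

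We next show that only exact membership is out of reach.

**Theorem 5.1.** *There is an algorithm which, given a finite set $\mathcal A\neq\emptyset$ of rational elasticity tensors and a rational $\delta>0$, returns a finite set within Hausdorff distance $\delta$ of $\mathcal G(\mathcal A)$.*

Thus $I\notin\mathcal G(\mathcal A)$ can always be confirmed by a finite computation, whereas $I\in\mathcal G(\mathcal A)$ cannot.

The proof rests on a decomposition of gradients into pieces of bounded complexity. The averaging over grids is borrowed from [NTV].

Let $\mathcal T_j$ be the triangulation of $\mathbb T^3$ by the planes $x_i\in2^{-j}\mathbb Z$ and $x_i-x_l\in2^{-j}\mathbb Z$ with $i\ne l$. These triangulations are nested, and each simplex is a translate of a dilate of one of the six simplices of $\mathcal T_0$. Given $n\in\mathbb N$, let $V_k$ be the space of continuous vector-valued functions which are affine on the simplices of $\mathcal T_{(k+1)n^2}$ and vanish on the faces of $\mathcal T_{kn^2}$.

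**Lemma 5.2.** *Let $u$ be a trigonometric polynomial on $\mathbb T^3$. Then there are $s\in\mathbb N_0$, a translate $v$ of $2^{-s}u(2^s\,\cdot)$ and finitely many $\phi_k\in V_k$, $k\geq0$, such that*
$$\Big\|\nabla v-\sum_k\nabla\phi_k\Big\|_2\le Cn^{-1/2}\|\nabla u\|_2,$$
*where $C$ is absolute.*

*Proof.* All norms are $L_2$-norms. We may assume that $n\ge5$ and $\|\nabla u\|=1$. Put $h_k=2^{-kn^2}$.

For each frequency $\xi\ne0$, at most $4n+1$ values $s\in\{0,\dots,n^2-1\}$ satisfy $\operatorname{dist}(s+\log_2|\xi|,n^2\mathbb Z)\le2n$. So for some $s$ these frequencies contribute at most $5/n$ to $\|\nabla v\|^2$. Up to a constant, the rest of $v$ is a finite sum $\sum_kW_k$, where $W_k$ has frequencies between $2^{2n}/h_k$ and $2^{-2n}/h_{k+1}$. Then
$$\|W_k\|\le2^{-2n}h_k\|\nabla W_k\|\qquad\text{and}\qquad\|\nabla^2W_k\|\le C2^{-2n}h_{k+1}^{-1}\|\nabla W_k\|.\tag7$$

Choose a smooth $\chi_k\colon\mathbb T^3\to[0,1]$ which vanishes on the faces of $\mathcal T_{kn^2}$, equals $1$ at distance more than $2^{-n}h_k$ from them, and satisfies $|\nabla^j\chi_k|\le C(2^{-n}h_k)^{-j}$ for $j\le2$. By averaging over translations we may arrange that $\sum_k\|(1-\chi_k)\nabla W_k\|^2\le C2^{-n}$. By (7),
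$$\|W_k\nabla\chi_k\|+h_{k+1}\|\nabla^2(\chi_kW_k)\|\le C2^{-n}\|\nabla W_k\|.$$
The nodal interpolant of $\chi_kW_k$ belongs to $V_k$, and the error in its gradient is at most $Ch_{k+1}\|\nabla^2(\chi_kW_k)\|$. Let $\nabla\phi_k$ be the orthogonal projection of $\nabla W_k$ onto $\nabla V_k$. It follows that
$$\sum_k\|\nabla W_k-\nabla\phi_k\|^2\le C2^{-n}.$$

It remains to bound the cross terms. Let $\mathbb E_l$ denote averaging over the simplices of $\mathcal T_{ln^2}$. Then $\mathbb E_l\nabla\phi_l=0$ and $\mathbb E_{l+1}\nabla\phi_l=\nabla\phi_l$. So the $\nabla\phi_l$ are mutually orthogonal, as are the $\nabla W_k$.

If $l>k$, then Poincaré's inequality and (7) give
$$\|(I-\mathbb E_l)\nabla W_k\|\le C2^{-2n}\frac{h_l}{h_{k+1}}\|\nabla W_k\|.$$
If $l<k$, then the divergence theorem and the trace inequality on each simplex give
$$\|\mathbb E_{l+1}\nabla W_k\|^2\le C\Big(\frac{\|W_k\|^2}{h_{l+1}^2}+\frac{\|W_k\|\,\|\nabla W_k\|}{h_{l+1}}\Big)\le C2^{-2n}\frac{h_k}{h_{l+1}}\|\nabla W_k\|^2 .$$
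In both cases $|(\nabla W_k,\nabla\phi_l)|\le C2^{-n-|k-l|}\|\nabla W_k\|\,\|\nabla W_l\|$. Hence $\|\sum_k(\nabla W_k-\nabla\phi_k)\|^2\le C2^{-n}$. ∎

We now use the well-known link between G-closures and quasiconvexity, see [Mil1] Chapter 31. Fix a rational basis $\sigma_1,\dots,\sigma_6$ of $\mathbb S$. Regard $u\colon\mathbb T^3\to\mathbb R^{72}$ as six displacements and six $3\times3$ matrix fields. Let $X_l(\nabla u)$ be the symmetrized gradient of the $l$-th displacement, and let $J_l(\nabla u)$ be the row-wise curl of the $l$-th matrix field. Then $X_l$ and $J_l$ are linear maps on $\mathbb R^{72\times3}$.

Fix a rational affine map $b\mapsto F_b$ on the symmetric operators on $\mathbb S$ such that $X_l(F_b)=\sigma_l$ and $J_l(F_b)=b\sigma_l$. Put
$$f(F)=\min_{a\in\mathcal A}\sum_l|J_l(F)-aX_l(F)|.$$

**Lemma 5.3.**

(a) *One can compute $R\ge1$ from $\mathcal A$ with the following property. If $b$ is the effective tensor of a composite, then there is a periodic $u\in H^1$ with $f(F_b+\nabla u)=0$ and $\|F_b+\nabla u\|_2\le R$.*

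(b) *There are $p\in(1,2)$ and $C_{\mathcal A}$ such that $\operatorname{dist}(b,\mathcal G(\mathcal A))\le C_{\mathcal A}\|f(F_b+\nabla u)\|_p$ for all $b$ and all periodic Lipschitz $u$.*

*Proof.* '(a)'. Take the cell solutions for the $\sigma_l$ and write the mean-zero parts of their stresses as curls. By the energy estimate and Korn's inequality one can take for $R$ any number larger than an absolute multiple of $(\max\|a\|+\max\|a^{-1}\|)^2$.

'(b)'. Let $\Gamma$ be the orthogonal projection onto $\mathcal E$. Choose $t>0$ with $\max_{a\in\mathcal A}\|I-ta\|<1$. A cell solution $r=e+\nabla^sw$ satisfies $r=e+\Gamma(I-ta)r$. By the Mikhlin and Riesz–Thorin theorems the norm of $\Gamma$ on $L_q$ tends to $1$ as $q\downarrow2$. Together with Korn's inequality this gives Meyers' estimate $\|e+\nabla w\|_q\le C_{\mathcal A}|e|$ for some $q>2$, uniformly over all composites. Let $p$ be the dual exponent.

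Put $F=F_b+\nabla u$, and choose a composite $a$ such that $a(x)$ attains the minimum in $f(F(x))$. Then
$$(b-\Lambda_a)\sigma_l:e=\int_{\mathbb T^3}\big(J_l(F)-aX_l(F)\big):(e+\nabla w).$$
Now use Hölder's inequality. ∎

**Proof of Theorem 5.1.** A **certificate** consists of a semi-algebraic function $g\colon\mathbb R^{72\times3}\to\mathbb R$, rational numbers $\eta,L>0$ and $n\in\mathbb N$ such that the following hold.

- **(C1)** $|g(F)-g(F')|\le L(1+|F|+|F'|)|F-F'|$ for all $F$ and $F'$.
- **(C2)** $g(F)\le2\eta(1+|F|^2)$ whenever $f(F)=0$.
- **(C3)** $|S|\,g(F)\le\int_Sg(F+\nabla\phi)$ for all $F$, all $S\in\mathcal T_0$ and all $\phi\in V_0$.

The space $V_0$ is finite dimensional, and the integral in (C3) is a finite sum. So by Tarski's theorem the certificates can be enumerated.

*Step 1. Each certificate gives a bound.* Let $b$ and $u$ be as in Lemma 5.3(a), and apply Lemma 5.2 to a Fourier truncation of $u$. Using (C3) on the simplices of $\mathcal T_{kn^2}$, successively for $k=0,1,\dots$, we obtain
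$$g(F_b)\le\int_{\mathbb T^3}g\Big(F_b+\sum_k\nabla\phi_k\Big).$$
The function $\nabla v$ has the same distribution as the gradient of the truncation. Use (C1), remove the truncation, and then use (C2). The result is
$$g(F_b)\le2\eta(1+R^2)+C_2LR^2n^{-1/2},\tag8$$
where $C_2$ is an absolute integer. By continuity (8) holds for all $b\in\mathcal G(\mathcal A)$.

*Step 2. These bounds are complete.* Let $b\notin\mathcal G(\mathcal A)$. The function
$$h(F)=\inf\Big\{\int_{\mathbb T^3}f(F+\nabla u)^p:u\text{ periodic and Lipschitz}\Big\}$$
is the quasiconvex envelope of $f^p$, see [Dac] Theorem 6.9. So $h$ is continuous and quasiconvex, and $0\le h\le f^p$. By Lemma 5.3(b), $h(F_b)>0$. Choose a rational $\eta>0$ with $2\eta(2+R^2)<h(F_b)$.

Since $p<2$, the quasiconvex function $g_0=\max(h,\eta|F|^2)$ equals $\eta|F|^2$ outside a ball. Mollification with an even kernel gives a quasiconvex function $g_1=\eta|F|^2+c+\varphi$, with $c$ constant, $\varphi\in C_c^\infty$ and $|g_1-g_0|\le\eta$.

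Choose a rational $c'$ and a compactly supported semi-algebraic $C^2$-function $\varphi'$ with $|c-c'|+\|\varphi-\varphi'\|_{C^2}\le\eta$. One can take for $\varphi'$ a polynomial times $(r^2-|F|^2)_+^3$, with $r$ a large integer. Put $g=2\eta|F|^2+c'+\varphi'$.

Then $g-g_1$ is convex. So $g$ is quasiconvex and (C3) holds for all $n$. Condition (C2) holds because $h$ vanishes where $f$ does, and (C1) holds for some $L$. Finally $g(F_b)\ge h(F_b)-2\eta$. Hence (8) fails if $n$ is large.

*Step 3. The algorithm.* By Steps 1 and 2 we can enumerate open semi-algebraic sets $O_1,O_2,\dots$ whose union is the complement of $\mathcal G(\mathcal A)$.

By Lemma 2.1(a), $\Lambda_a$ is continuous under almost everywhere convergence of $a$. So the effective tensors of the composites which are constant on the cubes of some dyadic grid are dense in $\mathcal G(\mathcal A)$. Each of them can be computed to any accuracy, because the Ritz method gives convergent upper bounds from the definition and convergent lower bounds from Lemma 2.1(c). Enumerate rational approximations $b_1,b_2,\dots$ of these tensors, with errors less than $\delta/2$.

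Stop at the first $k$ for which $O_1,\dots,O_k$ and the open $\delta$-balls about $b_1,\dots,b_k$ cover $\{b:\|b\|\le\max_{a\in\mathcal A}\|a\|\}$. This condition is decidable, and by compactness it eventually holds. The covered set contains $\mathcal G(\mathcal A)$, so $\{b_1,\dots,b_k\}$ is as required. ∎

## 6 More examples

We begin with the calculus of variations.

**Example 6.1.** Let $K\subset\mathbb Q^{10\times2}$ be finite. Then $0$ belongs to the quasiconvex hull $K^{\rm qc}$ if and only if $\inf_u\|\operatorname{dist}(\nabla u,K)\|_2=0$, where $u$ ranges over $H^1(\mathbb T^2,\mathbb R^{10})$, see [Mul] Section 4. We show that this property is undecidable.

Write $u=(u_1,u_2,u_3,w_1,w_2)\in\mathbb C^3\times\mathbb R^2\times\mathbb R^2$. Consider the matrices $(z_1\nu_1,z_2\nu_2,z_3\nu_3,W_1,W_2)$, with coordinates $(z,W_1,W_2)\in\mathbb R^{14}$. Let $\mathcal Y$ be the set on which $|W_i|\le CN$ and $(z,\operatorname{sym}W_1,\operatorname{sym}W_2)\in\mathcal K$. Obtain $K$ from $\mathcal Y$ as $Y$ was obtained in the proof of Theorem 4.1.

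If $0\in K^{\rm qc}$, then Theorem 3.2 gives a tiling. Conversely, given a tiling, take
$$u_j=\frac{Z_j}{\mathrm i\pi}\qquad\text{and}\qquad w_i=\sum_{[p]=i}T_n(p)\,w(\cdot-p),$$
where $w\in C_c^\infty(U_0,\mathbb R^2)$ satisfies $w(x)=x$ on $U_{1/2}$. All coordinate vectors of $\mathbb R^{14}$ are rank-one matrices. So Lemmas 3.1 and 4.4 give $0\in K^{\rm qc}$, as in Step 2 of that proof.

The remaining two examples concern conductivity, for which Lemma 2.1 holds with the gradient in place of $\nabla^s$.

**Example 6.2.** Let $K$ be as in Example 6.1. For $F\in K$ define a conductivity on $\mathbb R^2\times\mathbb R^{10}$ by
$$a_F=\begin{pmatrix}I&-F^T\\-F&I+FF^T\end{pmatrix},\qquad\text{so that}\qquad a_F^{-1}=\begin{pmatrix}I+F^TF&F^T\\F&I\end{pmatrix}.$$
We claim that $I\in\mathcal G(\{a_F:F\in K\})$ if and only if $0\in K^{\rm qc}$.

For $\sigma=(0,\theta)$ one has $a_F^{-1}\sigma=\sigma+(F^T\theta,0)$ and $a_F^{-1}\sigma\cdot\sigma=|\sigma|^2$. Suppose that the effective tensors $\Lambda_k$ of composites $a_{F_k}$ tend to $I$. By Lemma 2.1(b), $(F_k^T\theta,0)$ is within $o(1)$ of a periodic gradient for every $\theta$. Restricting to suitable two-dimensional slices gives $0\in K^{\rm qc}$.

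Conversely, let $F_k\colon\mathbb T^2\to K$ be within $o(1)$ of periodic gradients. Then $\Lambda_k^{-1}(0,\theta)\to(0,\theta)$ by Lemma 2.1(b). The field $a_{F_k}(e,0)=(e,-F_ke)$ is divergence free, so $\Lambda_k(e,0)\to(e,0)$. Hence $\Lambda_k\to I$.

So the G-closure problem for conductivity is undecidable in dimension $12$. Adding zero rows to $F$ gives the same in all higher dimensions.

**Example 6.3.** Let $\Omega=(0,1)^{12}$. Consider the Dirichlet-to-Neumann operators in $L_2(\partial\Omega)$ of measurable conductivities $a_{F_k}$ with $F_k\colon\Omega\to K$. We show that some sequence of these converges in the norm resolvent sense to the Dirichlet-to-Neumann operator of the Laplacian if and only if $0\in K^{\rm qc}$. So it is undecidable whether given materials can imitate the boundary measurements of a homogeneous body.

If $0\in K^{\rm qc}$, then Example 6.2 and periodic homogenization give a sequence which $H$-converges to $I$. Norm resolvent convergence follows from [EGW] Example 6.1 and Theorem 6.4.

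For the converse, pass to a subsequence which $H$-converges to some $a$. By the same results, $a$ has the same Dirichlet-to-Neumann operator as the Laplacian. Let $\iota$ now be the embedding of $\nabla H^1(\Omega)$, and let $\sigma=(0,\theta)$. Then $(\iota^*a\iota)^{-1}\sigma$ is the gradient of the solution with Neumann datum $\sigma\cdot\nu$, where $\nu$ is the outer normal. So it equals $\sigma+\nabla v$ with $v\in H_0^1(\Omega)$.

Write $(\iota^*a_{F_k}\iota)^{-1}\sigma=\sigma+\nabla v_k$. By [EGW] Proposition 6.2 we may assume that $v_k\to v$ weakly in $H^1(\Omega)$. As in Lemma 2.1(b),
$$\big\|a_{F_k}^{1/2}\big((F_k^T\theta,0)-\nabla v_k\big)\big\|_2^2=-\int_\Omega\sigma\cdot\nabla v_k\to0 .$$
Replace $v_k$ by $v+\chi(v_k-v)\in H_0^1(\Omega)$, where $\chi\in C_c^\infty(\Omega)$ takes values in $[0,1]$. The $F_k$ are uniformly bounded and $v_k\to v$ in $L_2(\Omega)$. So for large $k$ this changes the gradient arbitrarily little in $L_2$, provided that $\{\chi\neq1\}$ has small measure. Functions in $H_0^1(\Omega)$ extend periodically, and slicing gives $0\in K^{\rm qc}$.

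## References

[All] G. Allaire, *Shape optimization by the homogenization method*. Springer, 2002.

[Ber] R. Berger, The undecidability of the domino problem. *Mem. Amer. Math. Soc.* 66 (1966).

[CS] M. Camar-Eddine and P. Seppecher, Determination of the closure of the set of elasticity functionals. *Arch. Ration. Mech. Anal.* 170 (2003).

[CPW] T. S. Cubitt, D. Perez-Garcia and M. M. Wolf, Undecidability of the spectral gap. *Nature* 528 (2015).

[Dac] B. Dacorogna, *Direct methods in the calculus of variations*. Second edition, Springer, 2008.

[EGW] A. F. M. ter Elst, G. Gordon and M. Waurick, The Dirichlet-to-Neumann operator for divergence form problems. *Ann. Mat. Pura Appl.* 198 (2019).

[Gra] Y. Grabovsky, From microstructure-independent formulas for composite materials to rank-one convex, non-quasiconvex functions. *Arch. Ration. Mech. Anal.* 227 (2018).

[Hye] D. H. Hyers, On the stability of the linear functional equation. *Proc. Nat. Acad. Sci. U.S.A.* 27 (1941).

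[Kri] J. Kristensen, On the non-locality of quasiconvexity. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 16 (1999).

[LC] K. A. Lurie and A. V. Cherkaev, Exact estimates of conductivity of composites formed by two isotropically conducting media taken in prescribed proportion. *Proc. Roy. Soc. Edinburgh Sect. A* 99 (1984).

[Mil1] G. W. Milton, *The theory of composites*. Cambridge University Press, 2002.

[Mil2] G. W. Milton, Some open problems in the theory of composites. *Philos. Trans. Roy. Soc. A* 379 (2021).

[Mul] S. Müller, Variational models for microstructure and phase transitions. In *Lecture Notes in Math.* 1713, Springer, 1999.

[NTV] F. Nazarov, S. Treil and A. Volberg, The $Tb$-theorem on non-homogeneous spaces. *Acta Math.* 190 (2003).

[Rai] U. Raitums, On the local representation of G-closure. *Arch. Ration. Mech. Anal.* 158 (2001).

[Sve] V. Šverák, Rank-one convexity does not imply quasiconvexity. *Proc. Roy. Soc. Edinburgh Sect. A* 120 (1992).

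[Tars] A. Tarski, *A decision method for elementary algebra and geometry*. University of California Press, 1951.

[Tart] L. Tartar, *The general theory of homogenization*. Springer, 2009.
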